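\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}\newcommand{\Z}{{\mathbb Z}}\newcommand{\C}{{\mathbb C}}
\newcommand{\La}{\Lambda}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}
\newcommand{\st}[2]{\medskip\noindent{\bf #1} {\sl #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}
\title{On multi-dimensional interpolation on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a lattice in $\R^n$ is an interpolation set for functions with convex symmetric spectrum $S$ as soon as its points are $\pi n$ apart in the norm dual to $S$. The constant is best possible. This answers the lattice case of a question of Olevskii and Ulanovskii. We also show that Landau's density condition, imposed on all sublattices, becomes sufficient after the spectrum is dilated by the factor $1+\frac12+\dots+\frac1n$, which is again best possible. Both results follow from one sharp covering inequality. It also shows that Khinchine's flatness constant is $2n-O(\sqrt n)$, and proves the subspace flatness conjecture.
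\end{abstract}

\section{Introduction}

\subsection{Interpolation sets}

A convex body is a compact convex set with non-empty interior. It is called symmetric if $S=-S$. The Paley--Wiener space $PW_S$ is formed by the Fourier transforms, with kernel $e^{-it\cdot x}$, of the $L^2$-functions supported by $S$.

\st{Definition 1.1}{A countable set $\La\subset\R^n$ is an interpolation set (IS) for $PW_S$ if every sequence in $l^2(\La)$ is the restriction to $\La$ of a function from $PW_S$.}

In one dimension the basic result is due to Ingham \cite{In}.

\st{Theorem A}{If $\La\subset\R$ and $\inf_{\lambda\ne\lambda'}|\lambda-\lambda'|>\pi$, then $\La$ is an IS for $PW_{[-1,1]}$.}

All lattices below have full rank. For them interpolation is a covering problem, see \cite[Proposition 3.3]{OU}.

\st{Proposition B}{A lattice $\La$ is an IS for $PW_S$ if and only if $S+2\pi\La^*=\R^n$, where $\La^*$ is the dual lattice.}

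\subsection{Several variables}

Let $S$ be symmetric, and measure distances between nodes in the norm $\|\lambda\|_{S^o}=\max_{x\in S}x\cdot\lambda$. Olevskii and Ulanovskii \cite{OU} showed that the separation which guarantees interpolation must grow at least linearly with $n$. They also showed that separation $Cn$ suffices when $S$ is an $l^p$-ball. They conjectured that it suffices for every $S$, and pointed out that this was unknown even for lattices.

The best bound I know for general $S$ is $Cn\log n$. For lattices it is Banaszczyk's transference theorem \cite{Ba}. The equivalent flatness theorem was extended to non-symmetric bodies, with the same order, by Bizeul \cite{Bi}.

A second question is whether density can replace separation. Landau's condition \cite{Lan} is necessary, but for $n>1$ it is not sufficient even for lattices \cite[Corollary 3.1]{OU}. One may then impose it on every sublattice and ask by what factor the spectrum has to be dilated. This problem goes back, in geometric form, to Kannan and Lov\'asz \cite{KL}. They proved that the factor $n$ suffices and that $\log n$ is necessary. The subspace flatness conjecture \cite{Da} says that $C\log n$ suffices. Reis and Rothvoss \cite{RR} obtained $C\log^3n$, and the best bound reported in \cite{AC} is $C\log^{3/2}n$; see also \cite{LRR}.

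\subsection{Results}

\st{Theorem 1.1}{Let $S\subset\R^n$ be a symmetric convex body and $\La$ a lattice. If $\|\lambda\|_{S^o}\ge\pi n$ for all non-zero $\lambda\in\La$, then $\La$ is an IS for $PW_S$. For every $n$, the number $\pi n$ cannot be decreased.}

The exact constant uses the symmetric Mahler inequality, proved in the recent preprint \cite{Mah}. If one relies only on Kuperberg's published estimate \cite{Ku}, the same proof gives $4n$ in place of $\pi n$. The next theorem uses neither.

Let $E\ne\{0\}$ be a subspace spanned by vectors of $\La$. Denote by $S_E$ the orthogonal projection of $S$ on $E$, and by $D(\La\cap E)$ the density of $\La\cap E$ in $E$. Set
$$
r(S,\La):=\inf_E\frac1{2\pi}\left(\frac{|S_E|}{D(\La\cap E)}\right)^{1/\dim E},\qquad H_n:=1+\frac12+\dots+\frac1n .
$$

\st{Theorem 1.2}{Let $S\subset\R^n$ be a convex body and $\La$ a lattice.

(i) If $\La$ is an IS for $PW_S$, then $r(S,\La)\ge1$.

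(ii) If $r(S,\La)\ge H_n$, then $\La$ is an IS for $PW_S$.

\noindent For every $n$, the number $H_n$ cannot be decreased, even for symmetric $S$.}

Part (i) is the familiar necessary condition. I have not proved the conjecture of \cite{OU} for sets that are not lattices; see sec.~5.

In sec.~2 we state the covering inequality and derive its consequences. Sections 3 and 4 prove it. A lattice point is detected as an exponent in the Laurent series of a holomorphic function on $(\C\setminus\{0\})^n$, and this function comes from H\"ormander's theorem.

Several ideas are borrowed from algebraic geometry. Cutting down the singular locus of a weight step by step is the method of Angehrn and Siu \cite{AS}, and step 2 of sec.~4 is a weighted form of Helmke's deficit argument \cite{He}. Averaging over bases of sections comes from \cite{FO,BJ}. Lemma 3.1 is a variant of an inequality of Xu and Zhuang \cite{XZ}. Ambro and Ito \cite{AI} related the flatness theorem to adjoint linear systems. The recent work on Fujita's freeness conjecture \cite{Han,Fuj} suggested the present approach, in particular minimizing over valuations and bases at the same time. No result of \cite{Han,Fuj} is used.

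We write $|S|$ for the volume of $S$ in the relevant dimension, $h_S(y)=\max_{x\in S}x\cdot y$ for its support function, and $B$ for the Euclidean unit ball. If $0$ is interior to $S$, then $\|x\|_S=\min\{t\ge0:x\in tS\}$ and $S^o=\{h_S\le1\}$.

\section{Coverings}

\subsection{The covering inequality}

The covering radius $\mu(S):=\min\{t:tS+\Z^n=\R^n\}$ does not change when $S$ is translated. By an {\it integer map of rank $d$} we mean a surjection $P:\R^n\to\R^d$ given by an integer matrix.

\st{Theorem 2.1}{Let $S\subset\R^n$ be a convex body and $0<a_1\le\dots\le a_n$. Suppose that
\begin{equation}\label{hyp}
d!\,|PS|\ge a_1a_2\cdots a_d
\end{equation}
for all $1\le d\le n$ and all integer maps $P$ of rank $d$. Then
$$\mu(S)\le\frac1{a_1}+\dots+\frac1{a_n}.$$}

For $n=2$ this corresponds to inequalities between area and lattice width in \cite{AW}. The theorem is sharp for every sequence $a_j$.

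\st{Example 2.1}{The body $S=\{x:\sum_j2|x_j|/a_j\le1\}$ satisfies (\ref{hyp}), and $\mu(S)=\sum_j1/a_j$.}

Indeed, some $d\times d$ minor of $P$ is a non-zero integer. So $|PS|$ is at least the volume of a $d$-dimensional coordinate section of $S$, which gives (\ref{hyp}). A point farthest from $\Z^n$ is $(\frac12,\dots,\frac12)$.

\subsection{Flatness}

The lattice width of $S$ is $w(S):=\min\{h_S(k)+h_S(-k):k\in\Z^n,\ k\ne0\}$. We use the following bounds for the volume product.

\st{Theorem C}{Every symmetric convex body $K\subset\R^d$ satisfies $|K||K^o|\ge\kappa^d/d!$ with $\kappa=\pi$ (Kuperberg \cite{Ku}), and in fact with $\kappa=4$ (\cite{Mah}).}

\st{Theorem 2.2}{Every convex body $S\subset\R^n$ satisfies $\mu(S)w(S)\le 8n/\kappa$. If $S$ is symmetric, then $\mu(S)w(S)\le4n/\kappa$. With $\kappa=4$ these bounds are $2n$ and $n$.}

\pf Let $P$ be an integer map of rank $d$, and put $K=PS-PS$ and $w=w(S)$. For non-zero $k\in\Z^d$, the vector $P^Tk$ is a non-zero integer vector, so $h_K(k)\ge w$. Thus $wK^o$ has no non-zero lattice point in its interior, and Minkowski's theorem gives $|K^o|\le(2/w)^d$. By Theorem C, $d!|K|\ge(\kappa w/2)^d$.

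The Rogers--Shephard inequality \cite{RS} gives $|K|\le\binom{2d}d|PS|\le4^d|PS|$. For symmetric $S$ we have $|K|=2^d|PS|$. Hence Theorem 2.1 applies with all $a_j$ equal to $\kappa w/8$, respectively $\kappa w/4$. \hfill$\Box$

\medskip
A body with no interior lattice point has $\mu\ge1$, so its width is at most $2n$. There are such simplices of width $2n-O(\sqrt n)$, see \cite{MSW}. Therefore the flatness constant, that is, the largest width of such a body, is $2n-O(\sqrt n)$.

The symmetric case answers the geometric question in \cite{OU}: if $K$ is symmetric and $K+\Z^n$ is a packing, then $w(K^o)\ge4$, so $\frac n4K^o+\Z^n$ is a covering. The cube shows that $\frac14$ is optimal.

\subsection{Proofs of Theorems 1.1 and 1.2}

Let $\gamma_1,\dots,\gamma_d$ be a basis of $\La\cap E$. Then $|S_E|/D(\La\cap E)$ is the volume of $\{(x\cdot\gamma_1,\dots,x\cdot\gamma_d):x\in S\}$. It follows that both theorems are invariant under dual linear changes of $S$ and $\La$. So we may take $\La=2\pi\Z^n$. By Proposition B, $\La$ is then an IS exactly when $\mu(S)\le1$.

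The hypothesis of Theorem 1.1 reads $w(S)\ge n$, and Theorem 2.2 gives $\mu(S)\le1$. Example 2.1 with all $a_j=a<n$ has $w(S)=a$ and $\mu(S)>1$, which proves sharpness.

In Theorem 1.2 we have $r(S,\La)=\inf_P|PS|^{1/d}$, the infimum being over integer maps of all ranks $d$. If $\mu(S)\le1$, then $PS+\Z^d=\R^d$, and (i) follows. For (ii), apply Theorem 2.1 with $a_j=jH_n$. Example 2.1 with $a_j=jH$, where $H<H_n$, has $r(S,\La)\ge H$ and $\mu(S)>1$. \hfill$\Box$

\medskip
Theorem 5.1 of \cite{OU} says that $|S||K|>(2\pi)^n$ is necessary for all $K$-separated sets to be IS for $PW_S$. For lattices we get a converse.

\st{Corollary 2.1}{Let $S,K$ be convex bodies, with $K$ symmetric. Suppose that $|S_E|\,|K\cap E|\ge(4\pi H_n)^{\dim E}$ for all subspaces $E\neq\{0\}$. Then every lattice $\La$ with $\La\cap K=\{0\}$ is an IS for $PW_S$.}

Indeed, Minkowski's theorem gives $D(\La\cap E)\le2^{\dim E}/|K\cap E|$, so that $r(S,\La)\ge H_n$.

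\subsection{Reduction to a weaker estimate}

In sec.~4 we prove

\st{Proposition 2.1}{Under the assumptions of Theorem 2.1,
$$\mu(S)\le\frac2{a_1}+\sum_{j=1}^n\frac1{a_j}.$$}

\noindent{\bf Proof of Theorem 2.1.} We remove the extra term by taking direct sums, whose covering radii add up (cf.\ \cite{CSS}). Assume that $0$ is interior to $S$, and set
$$S_q:=\{(x_1,\dots,x_q)\in\R^{nq}:\|x_1\|_S+\dots+\|x_q\|_S\le1\}.$$
Choose $x$ with $\min_{k\in\Z^n}\|x-k\|_S=\mu(S)$. The point $(x,\dots,x)$ shows that $\mu(S_q)\ge q\mu(S)$.

We claim that $S_q$ satisfies (\ref{hyp}) for the non-decreasing sequence in which each $a_j$ is repeated $q$ times. We use induction on $q$. Let $P:\R^{nq}\to\R^d$ be an integer map of rank $d$. After a unimodular change of coordinates in $\R^d$, we can write
$$P(x',x_q)=(P'x'+Lx_q,\ P''x_q),$$
where $P'$ and $P''$ are integer maps of ranks $d'$ and $d''$, with $d'+d''=d$. One of the ranks may be zero, and the corresponding volume is then $1$.

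Given $y''$, choose $x_q$ with $P''x_q=y''$ and $\|x_q\|_S=\|y''\|_{P''S}$. Then for all $y'$,
$$\|(y',y'')\|_{PS_q}\le\|y'-Lx_q\|_{P'S_{q-1}}+\|y''\|_{P''S}.$$
Use the identity $d!|K|=\int_{\R^d}e^{-\|y\|_K}dy$ and integrate first in $y'$. This gives
$$d!\,|PS_q|\ge d'!\,|P'S_{q-1}|\cdot d''!\,|P''S|.$$
By induction, the right side is at least a product of $d$ terms of the repeated sequence, and hence at least the product of its $d$ smallest terms. The claim follows.

Proposition 2.1 for $S_q$ now gives $q\mu(S)\le2/a_1+q\sum_j1/a_j$. Let $q\to\infty$. \hfill$\Box$

\section{Valuations}

\subsection{Known facts}

Let $T=(\C\setminus\{0\})^n$, and let $R$ be the ring of Laurent polynomials in $z_1,\dots,z_n$.

A {\it valuation} will mean a function $v=c\,\ord_E$ on $\C(z_1,\dots,z_n)$. Here $c>0$ is rational, and $E$ is a prime divisor on a smooth variety $Y$ with a proper birational morphism $\rho:Y\to T$. The {\it center} and the {\it log discrepancy} of $v$ are
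$$Z(v):=\rho(E),\qquad A(v):=c\,(1+\ord_E\operatorname{Jac}\rho)>0.$$
The center is an irreducible closed subvariety of $T$. If $x\in Z(v)$, then $v\ge0$ on the local ring at $x$. For $f\in R$, we have $v(f)>0$ exactly when $f$ vanishes on $Z(v)$.

For an ideal $\ga\subset R$, put $v(\ga)=\min_{f\in\ga}v(f)$, with $v(0)=\infty$. Also put $|\ga|^2=\sum|g|^2$, the sum being over a finite set of generators. Up to locally bounded factors, $|\ga|$ does not depend on the generators.

A {\it log resolution} of non-zero ideals $\ga_1,\dots,\ga_s$ is a morphism $\rho$ as above with two properties. Each $\ga_i$ pulls back to the ideal of a divisor, and the components $E_l$ of these divisors and of the Jacobian divisor have simple normal crossings. Log resolutions exist by Hironaka's theorem. We need four facts.

\medskip\noindent{\bf (V1)} (\cite[sec.~5]{JM}.) Fix a log resolution. For every valuation $v$ there are numbers $\beta_l\ge0$, vanishing unless $\rho(E_l)\supset Z(v)$, such that
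$$v(\ga_i)=\sum_l\beta_l\ord_{E_l}(\ga_i)\ \text{ for all } i,\qquad A(v)\ge\sum_l\beta_lA(\ord_{E_l}).$$

\noindent{\bf (V2)} (\cite[sec.~9.3]{Laz}.) Let $c_i\ge0$. The function $\prod|\ga_i|^{-2c_i}$ is integrable near $x$ if and only if $A(v)>\sum c_iv(\ga_i)$ for all $v$ with $x\in Z(v)$.

\medskip\noindent{\bf (V3)} Suppose that the generators of the $\ga_i$ depend algebraically on a point of a parameter variety. Then log resolutions can be chosen so that the vectors
$$\big(A(\ord_{E_l}),\ \ord_{E_l}\ga_1,\dots,\ord_{E_l}\ga_s\big)$$
belong to one finite set, for all $l$ and all values of the parameter.

To see this, resolve the total family. By generic smoothness, over a dense open set of parameters this restricts to log resolutions of the fibers with the same multiplicities. Then repeat the argument over the remaining closed set. See \cite[sec.~9.5.D]{Laz}.

\medskip\noindent{\bf (V4)} Let $g_1,\dots,g_s\in R$ be non-zero and $c>0$. If $(\sum|g_j|^2)^{-c}$ is integrable near $x$, then so is $\prod|g_j|^{-2c_j}$ for some $c_j\ge0$ with $\sum c_j=c$.

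This is a case of the summation formula for multiplier ideals \cite{Ta,JoM}:
$$\mathcal J\big((\ga_1+\dots+\ga_s)^c\big)=\sum_{c_1+\dots+c_s=c}\mathcal J(\ga_1^{c_1}\cdots\ga_s^{c_s}).$$
Indeed, a sum of proper ideals of a local ring is proper.

\subsection{Lemmas}

The first lemma allows us to add valuations.

\st{Lemma 3.1}{Let $u,v$ be valuations whose centers contain $x$, and let $F\subset R\setminus\{0\}$ be finite. There is a valuation $w$ such that $x\in Z(w)$ and
$$A(w)\le A(u)+A(v),\qquad w(f)\ge u(f)+v(f)\quad(f\in F).$$}

\pf Put $b_f=u(f)+v(f)$ and discard the $f$ with $b_f=0$. If nothing remains, take $w=u$. The remaining functions vanish at $x$.

Choose a positive integer $L$ such that all $q_f=L/b_f$ are integers, and let $\gb$ be the ideal generated by the $f^{q_f}$. Consider the valuations $w$ with $x\in Z(w)$ and $w(\gb)>0$. By (V1), the ratio $A(w)/w(\gb)$ attains its minimum $c$ on them. Take a minimizer and scale it so that $w(\gb)=L$. Then $w(f)\ge b_f$ and $A(w)=cL$.

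Let $0<c'<c$. By (V2), $|\gb|^{-2c'}$ is integrable near $x$. By (V4), so is $\prod|f|^{-2q_fc_f}$ for some $c_f\ge0$ with sum $c'$. Apply (V2) to $u$ and to $v$ and add:
$$A(u)+A(v)>\sum_f q_fc_fb_f=c'L.$$
It remains to let $c'\to c$. \hfill$\Box$

\medskip
From now on $S$ satisfies (\ref{hyp}) and contains $0$ in its interior. Let $V_m\subset R$ be the span of the monomials $z^\alpha$ with $\alpha\in mS\cap\Z^n$. These spaces increase and exhaust $R$.

In the rest of this section $X\subset T$ is an irreducible closed subvariety of dimension $d\ge1$, and $I$ is its ideal. The case $X=T$, $I=0$ is allowed.

\st{Lemma 3.2}{We have $\liminf_{m\to\infty}\ m^{-d}\dim V_m/(V_m\cap I)\ge a_1\cdots a_d/d!$.}

\pf Some $d$ of the coordinates form a transcendence basis of the function field $\C(X)$. On the field they generate, consider the Krull valuation that assigns to a polynomial its lexicographically smallest exponent in $\Z^d$. It extends to a Krull valuation $\nu$ of the finite extension $\C(X)$, with values in $\mathbb Q^d$.

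The homomorphism $\alpha\mapsto\nu(z^\alpha|_X)$ maps $\Z^n$ onto a free group of rank $d$. Identifying this group with $\Z^d$, we get an integer map $P$ with $P\Z^n=\Z^d$. Functions with distinct values of $\nu$ are linearly independent over $\C$. So the dimension in question is at least $\#P(mS\cap\Z^n)$.

The integer points of $\ker P$ form a lattice in $\ker P$. Hence there is $b$ with the following property: if $Py\in\Z^d$, then $y+bS$ contains an integer point $\alpha$ with $P\alpha=Py$. Consequently
$$P(mS\cap\Z^n)\supset(m-b)PS\cap\Z^d.$$
The last set has $(1+o(1))m^d|PS|$ elements, and (\ref{hyp}) completes the proof. \hfill$\Box$

\medskip
Fix rational numbers $\omega_1\ge3/a_1$ and $\omega_j\ge1/a_j$ for $2\le j\le n$. Let $0=s_1\le s_2\le\cdots$ be the numbers $\omega_1\gamma_1+\dots+\omega_d\gamma_d$, $\gamma\in\Z_{\ge0}^d$, listed with multiplicity. Counting lattice points in a simplex gives $s_j=(1+o(1))(d!\,\omega_1\cdots\omega_d\,j)^{1/d}$.

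Put $N=\dim V_m/(V_m\cap I)$. By Lemma 3.2, as $m\to\infty$,
$$\frac1N\sum_{j=1}^Ns_j=(1+o(1))\frac d{d+1}(d!\,\omega_1\cdots\omega_dN)^{1/d}\ge(1+o(1))\frac{d}{d+1}\,3^{1/d}m .$$
Since $(1+1/d)^d<3$, we can fix $m=m(X)$ so large that
\begin{equation}\label{m}
s_1+\dots+s_N\ge mN,\qquad\text{and } V_m\cap I\text{ generates }I.
\end{equation}
In particular $N\ge2$.

By a {\it basis for $X$} we mean a list $f_1,\dots,f_N\in V_m$ whose classes form a basis of $Q:=V_m/(V_m\cap I)$. To a basis we attach the ideal $\ga=\prod_j((f_j)+I)$. For a valuation $v$ define
$$\bar v(f):=\min\{v(f),v(I)\},\qquad \sigma_X(v):=\frac1{mN}\max\sum_{j=1}^N\bar v(f_j)=\frac1{mN}\max v(\ga),$$
where the maximum is over all bases for $X$.

The number $\bar v(f)$ depends only on the class of $f$ in $Q$. The sets $\{\bar v\ge s\}$, $s\le v(I)$, form a finite chain of subspaces of $Q$. Call a basis {\it adapted to $v$} if each of these subspaces is spanned by a part of it. An adapted basis has, for every $s$, the largest possible number of elements with $\bar v\ge s$. So it attains the maximum above. We also use the standard fact that any two chains of subspaces have a common adapted basis.

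\st{Lemma 3.3}{(i) If $\sigma_X(v)>0$, then $Z(v)$ is a proper subvariety of $X$. For each $x\in X$ there is a valuation $v$ with center $\{x\}$ and $\sigma_X(v)>0$.

(ii) In Lemma 3.1 one may require in addition that $\sigma_X(w)\ge\sigma_X(u)+\sigma_X(v)$, for finitely many $X$ at once.

(iii) Let $x$ be a smooth point of $X$, and let $\xi_1,\dots,\xi_d\in R$ vanish at $x$ and be local coordinates on $X$ there. If $x\in Z(v)$, $v(\xi_j)\ge\omega_j$ for $j\le d$, and $v(I)\ge s_N$, then $\sigma_X(v)\ge1$.}

\pf (i) If $\sigma_X(v)>0$, then $v(I)>0$ and $v(f)>0$ for some $f\notin I$. So $Z(v)\subset X\cap\{f=0\}$. Since $N\ge2$, some $f\in V_m\setminus I$ vanishes at a given point $x\in X$. Thus the order of vanishing at $x$ is a valuation with $\sigma_X>0$.

(ii) Include in $F$ generators of $I$ and a basis $f_j$ adapted to both $u$ and $v$. Then $w(I)\ge u(I)+v(I)$, and so $\bar w(f_j)\ge\bar u(f_j)+\bar v(f_j)$. Sum over $j$.

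(iii) Fix $j\le N$. Consider the $f\in Q$ whose Taylor series on $X$, in the coordinates $\xi$, contains no monomial $\xi^\gamma$ with $\omega\cdot\gamma<s_j$. They form a subspace of codimension at most $j-1$. In the local ring of $T$ at $x$, each such $f$ lies in the ideal generated by $I$ and the monomials $\xi^\gamma$ with $\omega\cdot\gamma\ge s_j$. Hence $\bar v(f)\ge s_j$.

It follows that the $j$-th smallest value of $\bar v$ on an adapted basis is at least $s_j$. Now use (\ref{m}). \hfill$\Box$

\section{Proof of Proposition 2.1}

Set $t=\omega_1+\dots+\omega_n$. It suffices to prove that $\mu(S)\le t$, since $t$ can be taken arbitrarily close to $2/a_1+\sum_j1/a_j$.

\medskip\noindent{\bf 1.} {\it A chain of subvarieties.} We construct irreducible varieties $T=X_0\supsetneq X_1\supsetneq\cdots$, Zariski open sets $T=U_0\supset U_1\supset\cdots$, numbers $\delta_k\ge0$, and valuations $v_1,v_2,\dots$. Write $\sigma_k$, $m_k$, $N_k$, $I_k$ for the objects attached to $X_k$ in sec.~3, and put
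$$G_k(v):=A(v)-\sum_{i<k}\delta_i\sigma_i(v).$$
The following properties will hold:

\smallskip
(a) $X_k$ meets $U_k$ and is smooth at all its points in $U_k$;

(b) $G_k(v)\ge0$ whenever $Z(v)$ meets $U_k$;

(c) for $k\ge1$, $Z(v_k)=X_k$ and $G_k(v_k)=0$.

\smallskip\noindent They are clear for $k=0$. Suppose that they hold for $k$ and that $\dim X_k\ge1$. Define
$$\delta_k:=\inf\left\{\frac{G_k(v)}{\sigma_k(v)}:\ Z(v)\cap U_k\ne\emptyset,\ \sigma_k(v)>0\right\}.$$
By Lemma 3.3 (i) and (b), $0\le\delta_k<\infty$.

We check that the infimum is attained. Take any bases for $X_0,\dots,X_k$, with ideals $\ga_0,\dots,\ga_k$, and set
$$p(v)=A(v)-\sum_{i<k}\frac{\delta_i}{m_iN_i}v(\ga_i),\qquad q(v)=\frac{v(\ga_k)}{m_kN_k}.$$
Then $p(v)\ge G_k(v)$ and $q(v)\le\sigma_k(v)$, with equalities when the bases are adapted to $v$. So $\delta_k$ is the infimum of $p(v)/q(v)$ over all bases and all $v$ with $Z(v)\cap U_k\ne\emptyset$ and $q(v)>0$.

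Fix the bases and a log resolution of the $\ga_i$. By (V1),
$$p(v)\ge\sum\beta_l\,p(\ord_{E_l}),\qquad q(v)=\sum\beta_l\,q(\ord_{E_l}).$$
The centers of the $E_l$ with $\beta_l>0$ meet $U_k$, so $p(\ord_{E_l})\ge0$ for them by (b). Hence one of these divisors has $q>0$ and a ratio $p/q$ not exceeding that of $v$. The bases form an algebraic family, so by (V3) only finitely many such ratios occur. Thus $p(v)/q(v)=\delta_k$ for some bases and some $v$, and this $v$ attains the original infimum.

Let $v_{k+1}$ be a minimizer. Put $X_{k+1}=Z(v_{k+1})$, and obtain $U_{k+1}$ by removing the singular locus of $X_{k+1}$ from $U_k$. Then (a)--(c) hold for $k+1$, and $X_{k+1}\subsetneq X_k$ by Lemma 3.3 (i).

The process ends with a point $X_r=\{x\}$, where $1\le r\le n$ and $x\in U_r$. All the $X_k$ are smooth at $x$.

\medskip\noindent{\bf 2.} {\it We claim that}
\begin{equation}\label{sum}
\delta_0+\dots+\delta_{r-1}\le t.
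\end{equation}
The tangent spaces of the $X_k$ at $x$ are nested. So we can list the functions $z_l-x_l$ as $\xi_1,\dots,\xi_n$ in such a way that, for every $k<r$, the first $\dim X_k$ of them are local coordinates on $X_k$.

We construct valuations $u_0,\dots,u_r$ satisfying
\begin{equation}\label{u}
x\in Z(u_k),\qquad u_k(\xi_j)\ge\omega_j\ \ (1\le j\le n),\qquad G_k(u_k)\le t-\sum_{i<k}\delta_i.
\end{equation}
The valuation $\omega_j\ord_{\{\xi_j=0\}}$ has log discrepancy $\omega_j$. Adding these $n$ valuations by Lemma 3.1 gives $u_0$. Since $I_0=0$, Lemma 3.3 (iii) gives $\sigma_0(u_0)\ge1$. So we may take $u_1=u_0$.

Let $1\le k<r$. Apply Lemma 3.1 and Lemma 3.3 (ii) to $u_k$ and $Mv_k$, where $M$ is a large integer and $F$ contains the $\xi_j$ and generators of $I_k$. We get a valuation $u_{k+1}$ with $x\in Z(u_{k+1})$, $u_{k+1}(\xi_j)\ge\omega_j$, and
$$u_{k+1}(I_k)\ge Mv_k(I_k),\qquad G_k(u_{k+1})\le G_k(u_k)+MG_k(v_k)=G_k(u_k).$$
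The last equality is (c). Since $v_k(I_k)>0$, Lemma 3.3 (iii) gives $\sigma_k(u_{k+1})\ge1$ when $M$ is large. Therefore
$$G_{k+1}(u_{k+1})=G_k(u_{k+1})-\delta_k\sigma_k(u_{k+1})\le G_k(u_k)-\delta_k,$$
and (\ref{u}) holds for $k+1$.

Finally, $G_r(u_r)\ge0$ by (b). This proves (\ref{sum}).

\medskip\noindent{\bf 3.} {\it The weight.} For each $k<r$ take a basis $f_{k1},\dots,f_{kN_k}$ for $X_k$ adapted to $v_r$, and let $\ga_k$ be its ideal. Let $g_{kl}$ be a linear basis of $V_{m_k}\cap I_k$. Define
$$\varphi:=\sum_{k<r}\frac{\delta_k}{m_kN_k}\sum_{j=1}^{N_k}\log\Big(|f_{kj}|^2+\sum_l|g_{kl}|^2\Big).$$
This function is plurisubharmonic on $T$. By (\ref{m}), $e^{-\varphi}$ is locally comparable to $\prod_k|\ga_k|^{-2\delta_k/(m_kN_k)}$.

Write $z_j=e^{y_j+i\vartheta_j}$. Every $f\in V_m$ satisfies $|f(z)|\le C_fe^{mh_S(y)}$. Since $h_S\ge0$, (\ref{sum}) gives
\begin{equation}\label{gr}
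\varphi(z)\le2t\,h_S(y)+C.
\end{equation}

By (b) and (c),
$$A(v)\ge\sum_{k<r}\frac{\delta_k}{m_kN_k}\,v(\ga_k)\qquad\text{if }Z(v)\cap U_r\ne\emptyset,$$
and equality holds for $v=v_r$. Fix $\epsilon>0$. The valuation $v_r$ is positive on the maximal ideal $\mathfrak m_x$, so we can choose $0<\theta<1$ with $(1-\theta)A(v_r)\le\epsilon\,v_r(\mathfrak m_x)$. By (V2),
\begin{equation}\label{int}
\begin{split}
&e^{-\theta\varphi}\ \text{ is locally integrable on }U_r,\\
&e^{-\theta\varphi}|z-x|^{-2\epsilon}\ \text{ is not integrable near }x.
\end{split}
\end{equation}

\medskip\noindent{\bf 4.} {\it A lattice point.} We use H\"ormander's theorem in the following form \cite{De}. Let $\psi$ be plurisubharmonic on an $n$-dimensional Stein manifold, and suppose $i\partial\bar\partial\psi$ dominates a K\"ahler form. Then every $\bar\partial$-closed $(n,1)$-form that is square integrable with weight $e^{-\psi}$ equals $\bar\partial$ of an $(n,0)$-form that is square integrable with the same weight.

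On $T$ we identify $(n,0)$-forms with functions by means of $\bigwedge_j dz_j/z_j$. The $L^2$-norm of such a form is then taken with respect to $dy\,d\vartheta$, whatever the K\"ahler form.

Take any $\eta\in\R^n$ and put
$$\psi:=\theta\varphi+\epsilon\log|z-x|^2+\epsilon\sqrt{1+|y|^2}+2\eta\cdot y,\qquad K:=\eta+tS+2\epsilon B.$$
The third term is smooth and strictly plurisubharmonic, and it supplies the K\"ahler form. By (\ref{gr}), $\psi\le2h_K(y)+C$.

Let $\chi$ be a smooth function with compact support in $U_r$ that equals $1$ near $x$. By (\ref{int}), $e^{-\psi}$ is integrable on the support of $\bar\partial\chi$. So there is a function $g$ with
$$\bar\partial g=\bar\partial\chi,\qquad\int_T|g|^2e^{-\psi}\,dy\,d\vartheta<\infty.$$
Near $x$ the function $g$ is holomorphic and $e^{-\psi}$ is not integrable. Hence $g(x)=0$.

Thus $\Phi=\chi-g$ is holomorphic on $T$, $\Phi(x)=1$, and $\int_T|\Phi|^2e^{-2h_K(y)}dy\,d\vartheta<\infty$. Expand $\Phi=\sum_{\alpha\in\Z^n}c_\alpha z^\alpha$. Parseval's identity in $\vartheta$ gives
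$$\sum_\alpha|c_\alpha|^2\int_{\R^n}e^{2\alpha\cdot y-2h_K(y)}\,dy<\infty .$$
If $\alpha\notin K$, then the exponent is positive on an open cone and the integral diverges. Since some $c_\alpha$ is non-zero, $K$ contains a lattice point.

Letting $\epsilon\to0$, we see that the compact set $\eta+tS$ contains a lattice point. As $\eta$ is arbitrary, $\mu(S)\le t$. \hfill$\Box$

\section{Questions}

1. Is every set $\La$ with $\inf_{\lambda\ne\lambda'}\|\lambda-\lambda'\|_{S^o}>\pi n$ an IS for $PW_S$? For $n=1$ this is Theorem A, and by Theorem 1.1 no smaller constant is possible. I cannot prove it even with $Cn$ in place of $\pi n$.

The argument of sec.~4 produces the point $x$ and does not allow one to prescribe it. This is harmless for a lattice, which is a single point of the quotient group. A general set would require singularities at many prescribed points.

\medskip\noindent 2. The strongest form of the conjecture in \cite{OU} asks for an $L^2$-function concentrated on $S$ whose Fourier transform is concentrated on $CnS^o$. It also remains open here. Theorem 1.1 shows that lattices cannot provide a counterexample.

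\medskip\noindent 3. What is the true order of the difference between $2n$ and the flatness constant?

\end{document}
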